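\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PV}{P\negthinspace v\negthinspace B_n}
\newcommand{\PF}{P\negthinspace f\negthinspace B_n}
\newcommand{\vB}{v\negthinspace B_n}
\newcommand{\pv}{\mathfrak{pvb}_n}
\newcommand{\qtr}{\mathfrak{qtr}_n}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ab}{\mathrm{ab}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{The Pure Virtual Braid Group is Residually Torsion-Free Nilpotent and Integrally Quadratic}
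\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
P.~Lee proved that the pure virtual braid group is quadratic over $\Q$, so that it has a rational universal finite type invariant. We show that, for any number of strands, it has a universal finite type invariant which is defined over $\Z$ and is injective. In particular the group is residually torsion-free nilpotent, as was previously known for at most three strands, and the virtual braid group is residually finite. We also show that the finite type filtration is exactly the filtration seen by the quantum $R$-matrices of Manin triples. The infinitesimal form of this result answers a question of Bartholdi, Enriquez, Etingof and Rains.
\paragraph{MSC subject class:} Primary: 20F36; Secondary: 16S34, 16T25, 17B62, 20F14, 20F40
\paragraph{Keywords:} Pure virtual braid group; Residual nilpotence; Finite type invariants; Hopf algebras; Manin triples
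\end{abstract}

\tableofcontents

\section{Introduction}

The pure virtual braid group $\PV$, $n\geq 2$, has generators $R_{ij}$, $1\leq i\neq j\leq n$, and relations
\begin{align}
R_{ij}R_{ik}R_{jk}&=R_{jk}R_{ik}R_{ij}, \label{QYB}\\
R_{ij}R_{kl}&=R_{kl}R_{ij}, \label{QC}
\end{align}
where different letters stand for different indices. The virtual braid group is $\vB=\PV\rtimes S_n$ \cite{Bard}.

The infinitesimal counterpart of $\PV$ is the graded Lie ring $\qtr$, with generators $r_{ij}$ of degree 1 and relations
\begin{align}
[r_{ij},r_{ik}]+[r_{ij},r_{jk}]+[r_{ik},r_{jk}]&=0, \label{CYB}\\
[r_{ij},r_{kl}]&=0. \label{CC}
\end{align}
We write $\pv$ for its enveloping ring. Both are taken over $\Z$ in this paper. Imposing $R_{ij}R_{ji}=1$, respectively $r_{ij}+r_{ji}=0$, gives the pure flat braid group $\PF$ and its Lie ring.

Let $I$ be the augmentation ideal of $\Z\PV$. Sending $r_{ij}$ to the class of $R_{ij}-1$ defines a surjection of graded rings
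\[
\mu:\pv\longrightarrow \gr\Z\PV=\bigoplus_{k\geq 0}I^k/I^{k+1}.
\]
Lee \cite{Lee} proved that $\Q\otimes\mu$ is an isomorphism, as conjectured in \cite{BEER}. This identifies the rational finite type invariants of pure virtual braids, but it does not say whether they distinguish braids. We will prove the following for every $n$ (Theorem \ref{ThmMain}).
\begin{enumerate}
\item[(a)] The map $\mu$ is an isomorphism of free abelian groups.
\item[(b)] We have $\bigcap_k I^k=0$, and $\PV$ is residually torsion-free nilpotent.
\item[(c)] An element of $\Z\PV$ lies in $I^k$ if and only if it vanishes to order $\hbar^k$ under the quantum $R$-matrix of every finite dimensional Manin triple.
\end{enumerate}
Statements (a) and (b) give a universal finite type invariant which is integral and injective.

Statement (a) is the mildest of the three: given Lee's theorem, it amounts to the absence of torsion in $\pv$. Statement (b) was proved for $n=3$ by Bardakov, Mikhailov, Vershinin and Wu \cite{BMVW}. The case $n\geq4$ is recorded as open, for both $\PV$ and $\PF$, by Suciu and Wang \cite{SW1}, and we know of no later result on it. Statement (c) rests on showing that solutions of the classical Yang-Baxter equation detect all of $\qtr$. It follows that $\qtr$ injects into Enriquez's universal algebra \cite{En}, which answers a question in \cite{BEER}. For the classical pure braid groups, the analogues of these statements are due to Kohno \cite{Kohno}, Falk and Randell \cite{FR}, and Bar-Natan \cite{BN}.

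The proof of (b) uses a theorem of Chterental \cite{Cht}, in the form given by Bar-Natan, Dancso and van der Veen \cite{BDV}: a virtual braid is determined by its `over then under' diagram. The relation between such diagrams and formulas in a Hopf algebra is also explained in \cite{BDV}. We show that connected graded Hopf algebras give unipotent representations, and that after doubling the lower strands one can read the diagram off from these representations. The last step is a Gauss diagram count as in \cite{GPV}, combined with a top-term argument like that of Magnus for free groups \cite{MKS}.

The proof of (a) and (c) is an induction on the number of strands. It is modelled on Drinfeld's embedding of the Lie algebra of the pure braid group into a Lie algebra of derivations \cite{Dr2}. To make the induction close, we enlarge $\qtr$ by generators which act as symmetries of the $r$-matrix. We then pass to the group by Etingof-Kazhdan quantization, as suggested in \cite{BEER}. We use neither Lee's theorem nor Koszulness, so we also obtain a new proof of the former.

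Section \ref{SecBack} collects the background that we need. Section \ref{SecOver} states two detection theorems, one for the group and one for the Lie ring, and Section \ref{SecProofs} proves them. Section \ref{SecMain} deduces the main theorem and its corollaries. Section \ref{SecFinal} mentions some questions which remain.

\section{Background}
\label{SecBack}

\subsection{Finite Type Invariants and Unipotent Representations}

An invariant of pure virtual braids is of finite type if its linear extension vanishes on some $I^k$. An \emph{integral universal finite type invariant} is an additive map $Z$ from $\Z\PV$ to the degree completion of $\pv$ which sends $I^k$ into degrees $\geq k$ and satisfies $\gr Z\circ\mu=\id$.

We call a finite dimensional representation over $\Q$ \emph{unipotent} if it has an invariant flag with trivial action on the successive quotients. The following lemma is standard.

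\begin{lemma}
\label{LemUnip}
Suppose that every nontrivial element of a group $G$ acts nontrivially in some unipotent representation. Then $G$ is residually torsion-free nilpotent, and the powers of the augmentation ideal of $\Z G$ intersect in $0$.
\end{lemma}

\begin{proof}
Unitriangular groups over $\Q$ are torsion-free and nilpotent, which gives the first claim. Let $0\neq a\in\Z G$. Taking a direct sum, we find a unipotent representation $V$ which is injective on the support of $a$. Some polynomial in its matrix coefficients equals $1$ at one element of the support and $0$ at the others. Hence $a$ acts nontrivially on some tensor power $V'$ of $V$. This is again unipotent, so it is killed by the $(\dim V')$-th power of the augmentation ideal.
\end{proof}

\subsection{Gauss Diagrams and Chterental's Theorem}

A Gauss diagram consists of $n$ oriented intervals, called strands, and finitely many signed arrows with distinct endpoints on the strands. An arrow records a crossing, with its tail on the upper strand and its head on the lower one. A word in the generators of $\PV$, read from left to right, gives a Gauss diagram: the letter $R_{ij}^{\pm1}$ is an arrow of sign $\pm1$ from strand $i$ to strand $j$.

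Two arrows form a \emph{bigon} if their tails are adjacent and their heads are adjacent, in either order. If in addition their signs are opposite, they form a \emph{cancelling pair}. A Reidemeister II move inserts or removes a cancelling pair. Exchanging the two sides of (\ref{QYB}), drawn on three disjoint subintervals of the strands, is a Reidemeister III move.

A diagram is \emph{acyclic} if there is no closed path following strands and arrows forwards. It is \emph{OU} (over then under) if on each strand all tails precede all heads. OU diagrams and diagrams of words are acyclic.

\begin{theorem}[Chterental \cite{Cht}; in this form \cite{BDV}, Theorem 4.1]
\label{ThmCht}
If the diagram of a word $w$ can be changed into the diagram without arrows by Reidemeister moves, passing only through acyclic diagrams, then $w=1$ in $\PV$.
\end{theorem}

\subsection{Manin Triples and Quantization}
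\label{SubManin}

A \emph{Manin triple} will mean a finite dimensional Lie algebra $\fd$ over $\Q$, with a nondegenerate invariant symmetric form $(\ ,\ )$ and a vector space decomposition $\fd=\fd^+\oplus\fd^-$ into isotropic subalgebras. We write $x=x^++x^-$ accordingly. If $e_\alpha\in\fd^+$ and $e^\alpha\in\fd^-$ are dual bases, then $r=\sum e^\alpha\otimes e_\alpha$ satisfies the classical Yang-Baxter equation \cite{Dr1}. Placing $r$ in the factors $i$ and $j$ therefore defines a ring homomorphism
\[
\phi_\fd:\pv\longrightarrow U(\fd)^{\otimes n}.
\]

\begin{theorem}[Etingof and Kazhdan \cite{EK}, Section 5]
Let $A$ be a unital associative algebra over a field of characteristic $0$, and let $r\in A\otimes A$ satisfy the classical Yang-Baxter equation. Then there is a solution $R\in(A\otimes A)[[\hbar]]$ of $R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}$ with $R\equiv 1+\hbar r \pmod{\hbar^2}$.
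\end{theorem}

For each Manin triple fix such an $R$, with $A=U(\fd)$. It defines a ring homomorphism
\[
\rho_\fd:\Z\PV\longrightarrow U(\fd)^{\otimes n}[[\hbar]]
\]
with $\rho_\fd(I^k)\equiv0\pmod{\hbar^k}$. If $a\in I^k$ has class $\mu(\alpha)$ in $I^k/I^{k+1}$, with $\alpha$ homogeneous of degree $k$, then
\begin{equation}
\rho_\fd(a)\equiv\hbar^k\phi_\fd(\alpha)\pmod{\hbar^{k+1}}. \label{Leading}
\end{equation}

\section{Overview of the Detection Theorems}
\label{SecOver}

\subsection{Representations from Connected Hopf Algebras}

Let $H=\bigoplus_{k\geq0}H_k$ be a graded Hopf algebra over $\Q$, with $H_0=\Q$ and all $H_k$ finite dimensional. We call such an $H$ \emph{connected}. No sign rule is used. The antipode $S$ is bijective, the counit is denoted $\varepsilon$, and we use Sweedler notation.

On $M=H\otimes H$ define an action and a coaction of $H$ by
\[
h\cdot(a\otimes b)=h_{(1)}aS(h_{(3)})\otimes h_{(2)}b,\qquad
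\delta(a\otimes b)=a_{(1)}\otimes(a_{(2)}\otimes b).
\]
Write $\delta(m)=m_{(-1)}\otimes m_{(0)}$. The formulas give at once the Yetter-Drinfeld condition \cite{Yet}
\[
\delta(h\cdot m)=h_{(1)}m_{(-1)}S(h_{(3)})\otimes h_{(2)}\cdot m_{(0)} .
\]
Put $R(m\otimes m')=m_{(0)}\otimes m_{(-1)}\cdot m'$. By this condition, both $R_{12}R_{13}R_{23}$ and $R_{23}R_{13}R_{12}$ send $m\otimes m'\otimes m''$ to
\[
m_{(0)}\otimes m_{(-1)}\cdot m'_{(0)}\otimes m_{(-2)}m'_{(-1)}\cdot m''.
\]
The inverse of $R$ is obtained by replacing $m_{(-1)}$ with $S^{-1}(m_{(-1)})$. Explicitly, $R$ and $R^{-1}$ send $(a\otimes b)\otimes(a'\otimes b')$ to
\begin{align}
&(a_{(4)}\otimes b)\otimes\big(a_{(1)}a'S(a_{(3)})\otimes a_{(2)}b'\big), \label{Rplus}\\
&(a_{(4)}\otimes b)\otimes\big(S^{-1}(a_{(3)})a'a_{(1)}\otimes S^{-1}(a_{(2)})b'\big), \label{Rminus}
\end{align}
respectively. Relations (\ref{QYB}) and (\ref{QC}) are unchanged when words are reversed. We may therefore let $\PV$ act on $M^{\otimes n}$ on the \emph{right}, with $R_{ij}$ acting as $R$ in the factors $i$ and $j$. The action preserves degree.

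\begin{theorem}
\label{ThmHopf}
For every connected $H$, each graded component of $M^{\otimes n}$ is a unipotent representation of $\PV$. Every nontrivial element of $\PV$ acts nontrivially on $M^{\otimes n}$ for some connected $H$.
\end{theorem}

\subsection{Dotted Lie Rings and Poisson Brackets}

Let $D$ be a finite set, whose elements we call \emph{dots}. Let $\q_m^D$ be the graded Lie ring with degree 1 generators $r_{ij}$ ($1\leq i\neq j\leq m$) and $z^{(i)}$ ($z\in D$, $1\leq i\leq m$). Its relations are (\ref{CYB}), (\ref{CC}) and
\begin{equation}
[z^{(i)},z'^{(j)}]=0,\qquad [z^{(k)},r_{ij}]=0,\qquad [z^{(i)}+z^{(j)},r_{ij}]=0, \label{Dots}
\end{equation}
for $z,z'\in D$ and distinct indices. Thus $\q_n^\emptyset=\qtr$.

A \emph{$D$-marked} Manin triple is a Manin triple together with, for each dot, an element $z\in\fd^-$ such that $[z,\fd^+]\subseteq\fd^+$. The operator $\ad z$ is skew and preserves $\fd^+$ and $\fd^-$. So it commutes with the projections $x\mapsto x^\pm$ and annihilates $r$.

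The form identifies $S(\fd)^{\otimes m}$ with the ring $\Q[\fd^m]$ of polynomial functions of $x_1,\dots,x_m\in\fd$. This ring carries the Lie-Poisson bracket
\[
\{f,g\}=\sum_j\big(x_j,[\nabla_jf,\nabla_jg]\big),
\]
where $\nabla_j$ is the gradient in $x_j$. The tensor $r$, placed in the factors $i$ and $j$, becomes the function $(x_i^+,x_j^-)$. We obtain a homomorphism of Lie rings
\[
\pi_\fd:\q_m^D\longrightarrow\Q[\fd^m],\qquad r_{ij}\mapsto(x_i^+,x_j^-),\quad z^{(i)}\mapsto(z,x_i).
\]

\begin{theorem}
\label{ThmPoisson}
For all $m$ and $D$, every nonzero element of $\q_m^D$ has nonzero image under $\pi_\fd$ for some $D$-marked Manin triple $\fd$.
\end{theorem}

\subsection{How the Theorems are Used}

Theorem \ref{ThmHopf} and Lemma \ref{LemUnip} give statement (b) of the Introduction. The case $D=\emptyset$ of Theorem \ref{ThmPoisson}, together with (\ref{Leading}), will give (a) and (c). The dots are needed only for the induction. When we remove the last strand, its crossings with the other strands behave, modulo commutators, like one new dot.

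\section{Postponed Proofs}
\label{SecProofs}

\subsection{Unipotence}

We prove the first claim of Theorem \ref{ThmHopf}. The operators $R_{ij}^{\pm1}$ are built from the structure maps of $H$ and from permutations of tensor factors. So any filtration of $H$ compatible with its Hopf structure induces an invariant filtration of $M^{\otimes n}$. The associated graded representation is the one attached to the associated graded Hopf algebra. We use two such filtrations. Both are finite in each degree, and we keep the original grading throughout.

First filter $H$ by the powers of $\ker\varepsilon$. The associated graded Hopf algebra $H'$ is generated by primitive elements. Next filter $H'$ by the spans of products of at most $k$ primitive elements. The associated graded $H''$ is again generated by primitive elements, so it is cocommutative. It is also commutative, since the commutator of two primitive elements is primitive. It suffices to prove the claim for $H''$.

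For $H''$ the action on $M$ reduces to $h\cdot(a\otimes b)=a\otimes hb$. Hence
\[
R\big((a\otimes b)\otimes(a'\otimes b')\big)=(a_{(2)}\otimes b)\otimes(a'\otimes a_{(1)}b').
\]
Thus $R_{ij}-1$ strictly increases the sum of the degrees of the second factors of the $n$ copies of $M$. Filtering by this sum proves the claim. \qed

\subsection{Gliding and Hopf Algebra Formulas}

It is convenient to cut each strand of an OU diagram between its tails and its heads. More generally, a \emph{cut diagram} has $n$ oriented tail lines, some number $n'$ of oriented head lines, and arrows from tail lines to head lines. It is \emph{labelled} if each arrow $c$ carries an integer $k(c)$. The sign of $c$ is then defined to be $(-1)^{k(c)}$.

A labelled cut diagram $E$ defines a map $\Phi_E:H^{\otimes n}\to H^{\otimes n'}$, whose value on $a_1\otimes\dots\otimes a_n$ is computed as follows.
\begin{itemize}
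\item Apply the iterated coproduct to $a_i$, and give its $s$-th factor to the $s$-th tail on line $i$. If that line has no tails, apply $\varepsilon$.
\item Apply $S^{k(c)}$ to the factor given to each arrow $c$.
\item On each head line, multiply the arriving factors \emph{from right to left}, so that the first head gives the rightmost factor. An empty product is $1$.
\end{itemize}
For $w\in\PV$ define $L_w:H^{\otimes n}\to H^{\otimes n}$ by
\[
L_w(a_1\otimes\dots\otimes a_n)=(\varepsilon\otimes\id)^{\otimes n}\Big(\big((a_1\otimes1)\otimes\dots\otimes(a_n\otimes1)\big)\cdot w\Big).
\]
The construction in the next lemma is the gliding procedure of \cite{BDV}, with labels added to record powers of the antipode.

\begin{lemma}
\label{LemGlide}
For every word $w$ there is a labelled OU diagram $E_w$ such that:
\begin{enumerate}
\item $L_w=\Phi_{E_w}$ for every connected $H$;
\item the Gauss diagram underlying $E_w$ is obtained from that of $w$ by Reidemeister moves, passing only through acyclic diagrams.
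\end{enumerate}
\end{lemma}

\begin{proof}
For the empty word take the empty diagram. Let $w=R_{ij}^e w'$ with $e=\pm1$, and let $c_1,\dots,c_p$ be the arrows of $E_{w'}$ with tail on strand $j$, in order. Form $E_w$ by adding arrows $b$, $c_s'$ and $c_s''$ ($1\leq s\leq p$) as follows.
\begin{itemize}
\item Their tails come first on strand $i$, in the order $c_1',\dots,c_p',b,c_p'',\dots,c_1''$.
\item The head of $b$ is the first head on strand $j$. Its label is $0$ if $e=1$ and $-1$ if $e=-1$.
\item The head of $c_s$ is replaced by three consecutive heads. Their order is $c_s'',c_s,c_s'$ if $c_s$ has sign $e$, and $c_s',c_s,c_s''$ otherwise. The labels are $k(c_s')=k(c_s)$ and $k(c_s'')=k(c_s)+e$.
\end{itemize}

(1) Right multiplication on the second factor of each copy of $M$ commutes with $\PV$. Write $a=a_i$. By (\ref{Rplus}), when $e=1$ we obtain $L_w$ from $L_{w'}$ by substituting
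\[
a_i\mapsto a_{(4)},\qquad a_j\mapsto a_{(1)}a_jS(a_{(3)}),
\]
and multiplying the $j$-th output on the right by $a_{(2)}$. Now expand the coproducts in $\Phi_{E_{w'}}$ and renumber the factors of $a$. The arrow $c_s$ receives
\[
a_{(s)}\,a_{j(s)}\,S(a_{(2p+2-s)}),
\]
the extra right factor is $a_{(p+1)}$, and the factors after the first $2p+1$ go to the old tails on strand $i$. When $e=-1$, formula (\ref{Rminus}) gives instead
\[
S^{-1}(a_{(2p+2-s)})\,a_{j(s)}\,a_{(s)}
\]
and the extra right factor $S^{-1}(a_{(p+1)})$. In either case, applying $S^{k(c_s)}$ keeps the order of the three factors if $c_s$ is positive and reverses it if $c_s$ is negative. The result is $\Phi_{E_w}$.

(2) The diagram of $w$ is that of $w'$ with an arrow $b$ of sign $e$ added at the start of strands $i$ and $j$. Such an arrow lies on no closed path. By induction we may therefore replace the diagram of $w'$ by $E_{w'}$. It remains to move the head of $b$ past the tails of $c_1,\dots,c_p$ in turn.

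Consider one step, past the tail of $c=c_s$. Choose disjoint intervals $\alpha$ around the tail of $b$, $\beta$ around the head of $b$ and the tail of $c$, and $\gamma$ around the head of $c$. Insert a cancelling pair $c',c''$ from $\alpha$ to $\gamma$, where $c'$ has the sign of $c$, so that $\alpha$ reads $b,c',c''$. If $c$ has sign $e$, let $\gamma$ read $c'',c',c$, and apply to $b,c',c$ the relation
\[
R_{\alpha\beta}^eR_{\alpha\gamma}^eR_{\beta\gamma}^e=R_{\beta\gamma}^eR_{\alpha\gamma}^eR_{\alpha\beta}^e .
\]
If $c$ has sign $-e$, let $\gamma$ read $c,c',c''$, and apply to $b,c,c'$ the relation
\[
R_{\alpha\beta}^eR_{\beta\gamma}^{-e}R_{\alpha\gamma}^{-e}=R_{\alpha\gamma}^{-e}R_{\beta\gamma}^{-e}R_{\alpha\beta}^e .
\]
Both relations are rearrangements of (\ref{QYB}). Afterwards $\alpha$ reads $c',b,c''$, the interval $\beta$ reads $c,b$, and $\gamma$ reads as prescribed above.

Throughout this step, the arrows on the three intervals go from $\alpha$ to $\beta$, from $\alpha$ to $\gamma$, or from $\beta$ to $\gamma$. So there is no closed path inside the intervals. Moreover, every passage from the start of one interval to the end of another was already possible using $b$ and $c$. Hence all the diagrams are acyclic.
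\end{proof}

\subsection{Doubling, and the Proof of Theorem \ref{ThmHopf}}

Let $P$ be an unsigned cut diagram without bigons, and let $E$ be a signed cut diagram on the same lines. Define $\langle P,E\rangle$ as the sum, over the sets of arrows of $E$ which form a copy of $P$, of the product of their signs.

This number is unchanged when a cancelling pair is removed from $E$. Indeed, a set containing both arrows of the pair contains a bigon, and the sets containing exactly one of them cancel in pairs.

\begin{lemma}
\label{LemCount}
Let $P$ be an unsigned cut diagram without bigons, with $n'$ head lines and at least one arrow. There are a connected $H$, a homogeneous element $y\in H^{\otimes n}$ of positive degree, and a linear form $\ell$ on $H^{\otimes n'}$, such that $\ell(\Phi_E(y))=\langle P,E\rangle$ for all labelled cut diagrams $E$ on the same lines.
\end{lemma}

\begin{proof}
Let $p_i$ be the number of tails of $P$ on line $i$. Let $H$ be the free algebra on generators $y^i_{st}$ of degree $t-s$, for $1\leq i\leq n$ and $0\leq s<t\leq p_i$, with
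\[
\Delta y^i_{st}=\sum_{s\leq u\leq t}y^i_{su}\otimes y^i_{ut},\qquad y^i_{ss}=1 .
\]
This is a connected Hopf algebra. Put $y=y^1_{0p_1}\otimes\dots\otimes y^n_{0p_n}$, and abbreviate $y^i_s=y^i_{s-1,s}$.

Let $J$ be the two-sided ideal generated by the $y^i_{st}$ with $t-s\geq2$ and the products $y^i_sy^i_{s\pm1}$. We have $S(y^i_s)=-y^i_s$, so $S$ permutes these products. Also
\[
S(y^i_{st})=\sum_{s=u_0<\dots<u_l=t}(-1)^l\,y^i_{u_0u_1}\cdots y^i_{u_{l-1}u_l},
\]
and every term lies in $J$ when $t-s\geq 2$. Thus $S(J)\subseteq J$. Equality holds because $S$ is bijective on each finite dimensional graded component. So for every $k\in\Z$ we have $S^k(y^i_s)=(-1)^ky^i_s$, and $S^k(y^i_{st})\in J$ when $t-s\geq2$.

Now compute the image of $\Phi_E(y)$ in $(H/J)^{\otimes n'}$. The terms which can survive arise by choosing $p_i$ tails on each line $i$, giving them the letters $y^i_1,\dots,y^i_{p_i}$ in order, and giving $1$ to the other tails. Such a term is the product of the signs of the chosen arrows times an $n'$-tuple of words. This tuple determines, and is determined by, the unsigned diagram formed by the chosen arrows.

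The algebra $H/J$ has a basis consisting of the words in the $y^i_s$ with no subword $y^i_sy^i_{s\pm1}$. So the tuple is a basis element if the diagram has no bigon, and is zero otherwise. Let $\ell$ be the coefficient of the basis element corresponding to $P$.
\end{proof}

The diagram of a braid may contain bigons which do not cancel, as $R_{12}^2$ shows. We remove them by doubling. Given a signed or labelled cut diagram $E$, form $E^{(2)}$ as follows. Replace each head line by two copies of itself. Replace each arrow $c$ by two arrows $c^1,c^2$ with the same sign and label as $c$, where $c^s$ ends on the $s$-th copy. The tail of $c$ is replaced by consecutive tails, in the order $c^1,c^2$ if $c$ is positive and $c^2,c^1$ if $c$ is negative. Since $\Delta$ is multiplicative and $S$ reverses $\Delta$, we have
\begin{equation}
\Delta^{\otimes n'}\circ\Phi_E=\Phi_{E^{(2)}}. \label{Double}
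\end{equation}

\begin{lemma}
\label{LemDouble}
Removing a cancelling pair from $E$ changes $E^{(2)}$ by two successive removals of cancelling pairs. If $E$ has no cancelling pair, then $E^{(2)}$ has no bigon.
\end{lemma}

\begin{proof}
Let the tail of $c$ immediately precede that of $d$ in $E$. In $E^{(2)}$ the four corresponding tails read $c^s,c^t,d^t,d^s$ if the signs of $c$ and $d$ differ, and $c^s,c^t,d^s,d^t$ if they agree, where $\{s,t\}=\{1,2\}$. If $c,d$ is a cancelling pair, we can remove $c^t,d^t$ and then $c^s,d^s$. Conversely, the two arrows of a bigon end on the same line. So a bigon in $E^{(2)}$ must be a middle pair $c^t,d^t$ of the first kind, with the heads of $c$ and $d$ adjacent. Then $c,d$ is a cancelling pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmHopf}]
Only the second claim remains. Let $w$ be a word representing a nontrivial element. Forget the labels of $E_w$, keeping the signs, and remove cancelling pairs until none is left. Call the result $E$. All the diagrams in this process are OU, hence acyclic. By Lemma \ref{LemGlide}(2) and Theorem \ref{ThmCht}, $E$ has at least one arrow.

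Let $P$ be $E^{(2)}$ without its signs. It has no bigon by Lemma \ref{LemDouble}, so we may take $H,y,\ell$ from Lemma \ref{LemCount}. By Lemma \ref{LemGlide}(1), equation (\ref{Double}) and Lemma \ref{LemDouble},
\[
\ell\big(\Delta^{\otimes n}L_w(y)\big)=\langle P,E_w^{(2)}\rangle=\langle P,E^{(2)}\rangle=\pm1 .
\]
The last equality holds because a copy of $P$ in $E^{(2)}$ must use all the arrows. On the other hand $L_1(y)=0$, since $y$ has positive degree. So $w$ acts nontrivially on $M^{\otimes n}$.
\end{proof}

\subsection{The Free Split Lie Algebra}
\label{SubSplit}

We now prepare the proof of Theorem \ref{ThmPoisson}. A Lie algebra is \emph{split} if it is given as a vector space direct sum of two subalgebras, marked $+$ and $-$. Morphisms of split Lie algebras commute with the two projections. We write $\Lie(\cdot)$ for a free Lie algebra.

Let $X$ be a positively graded vector space over $\Q$, finite dimensional in each degree. Define graded spaces $W^+$ and $W^-$, by induction on the degree, by
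\[
W^\pm=X^\pm\oplus(W^+\otimes W^-)^\pm ,
\]
where the superscripts on the right indicate separate copies. Let $\F$ be the graded Lie algebra generated by $W^+\oplus W^-$ with relations
\begin{equation}
[g,h]=(g\otimes h)^++(g\otimes h)^-\qquad(g\in W^+,\ h\in W^-). \label{SplitRel}
\end{equation}
We map $X$ into $\F$ by $x\mapsto x^++x^-$.

\begin{lemma}
\label{LemSplit}
\begin{enumerate}
\item $\F=\F^+\oplus\F^-$, where the subalgebra $\F^\pm$ is freely generated by $W^\pm$.
\item Every linear map from $X$ to a split Lie algebra extends uniquely to a morphism from $\F$.
\item As a Lie algebra, $\F$ is free on $W^+\oplus X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose homogeneous bases of $W^\pm$. In $U(\F)$ the relations rewrite each word $hg$ as $gh$ plus shorter words, and the words $hg$ have no overlaps. By the diamond lemma \cite{Berg}, multiplication gives a linear isomorphism $T(W^+)\otimes T(W^-)\cong U(\F)$. Hence $\Lie(W^+)\oplus\Lie(W^-)$ embeds in $\F$. By the Poincar\'e-Birkhoff-Witt theorem the two have the same dimension in each degree.

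(2) The images of $x^\pm$ and of $(g\otimes h)^\pm=[g,h]^\pm$ are forced, by induction on the degree, and they satisfy (\ref{SplitRel}).

(3) Each relation expresses one generator $(g\otimes h)^-$ in terms of $W^+$ and generators of lower degree. Eliminating these generators leaves $W^+\oplus X^-$ and no relations. We may replace $x^-$ by $x^++x^-$.
\end{proof}

Fix $m\geq1$ and $D$. From now on $X$ has as a basis the symbols
\[
z_1\cdots z_k\,x_j\qquad(k\geq0,\ z_1,\dots,z_k\in D,\ 1\leq j<m),
\]
of degree $k+1$. Each dot acts on $X$ by concatenation on the left, and on $W^\pm$ by the Leibniz rule. This respects (\ref{SplitRel}). So $\Lie(D)$ acts on $\F$ by derivations which preserve $\F^+$ and $\F^-$.

Let $\E$ be the product, over the isomorphism classes of $D$-marked Manin triples, of the spaces $\Q[\fd^{m-1}]\otimes\fd$ of polynomial maps $\fd^{m-1}\to\fd$. It is a split Lie algebra under pointwise operations. It contains the coordinate maps $x_j$ and the constant maps $z$. By Lemma \ref{LemSplit}(2) there is a morphism $\F\to\E$ with
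\[
z_1\cdots z_k\,x_j\longmapsto\ad z_1\cdots\ad z_k\,(x_j).
\]

\begin{lemma}
\label{LemModels}
This morphism is injective. Also, every nonzero element of $\Lie(D)$ has nonzero value in some $D$-marked Manin triple.
\end{lemma}

\begin{proof}
Let $\ff$ be the quotient of $\F\rtimes\Lie(D)$ by the elements of degree greater than $N$. It is finite dimensional. It is split by the images $\ff^+$ of $\F^+$ and $\ff^-$ of $\F^-\rtimes\Lie(D)$. Put
\[
\fd=\ff\ltimes\ff^*,\qquad \fd^\pm=\ff^\pm\oplus(\ff^\pm)^\perp ,
\]
where $\ff$ acts on the abelian ideal $\ff^*$ by the coadjoint action, and $\perp$ denotes the annihilator in $\ff^*$. With the form given by the pairing of $\ff$ and $\ff^*$, this is a Manin triple. Each dot lies in $\ff^-$ and normalizes $\ff^+$, hence also $(\ff^+)^\perp$. So the triple is $D$-marked.

Evaluate at the point of $\fd^{m-1}$ given by the symbols $x_1,\dots,x_{m-1}$. By uniqueness in Lemma \ref{LemSplit}(2), the resulting map $\F\to\E\to\fd$ is the natural map $\F\to\ff\subset\fd$. Both it and the map $\Lie(D)\to\fd$ are injective in degrees at most $N$, and $N$ is arbitrary.
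\end{proof}

We identify $\F$ with its image in $\E$. It is the smallest subalgebra which contains $X$ and is stable under the projections.

The Lie ring $\q_{m-1}^D$ acts on $\E$ through the factors $\Q[\fd^{m-1}]$, an element $u$ acting by $\{\pi_\fd(u),\cdot\}$. It acts by derivations which commute with the projections and with each $\ad z$. On the coordinate maps we find the vector fields familiar from the classical $r$-matrix formalism \cite{STS}:
\[
r_{ij}\cdot x_j=[x_j,x_i^+],\qquad r_{ij}\cdot x_i=[x_i,x_j^-],\qquad z^{(i)}\cdot x_i=[x_i,z].
\]
The remaining coordinate maps are killed. Since $\ad z$ preserves $\F$, each generator of $\q_{m-1}^D$ maps $X$ into $\F$, raising degree by one. It therefore preserves $\F$ and raises degree by one on it.

\subsection{Proof of Theorem \ref{ThmPoisson}}

We use induction on $m$, for all $D$ at once. The Lie ring $\q_0^D$ is zero. Let $m\geq1$, and put
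\[
a_j=r_{jm},\qquad b_j=r_{mj},\qquad t_j=a_j+b_j\qquad(j<m).
\]
Let $K\subseteq\q_m^D$ be the ideal generated by the $a_j$ and $b_j$. Let $U$ be the enveloping ring of $\q_{m-1}^D$, acting on $\q_m^D$ by the adjoint action.

\medskip\noindent\textbf{Step 1: Reduction to $K$.}
By the presentation, $\q_m^D/K$ is the product of $\q_{m-1}^D$ and the free Lie ring on the $z^{(m)}$. Let $\xi\in\q_m^D$ have image $(\xi',\xi'')$ in this product.

Setting some of the $x_j$ equal to zero is a Poisson homomorphism. Setting $x_m=0$ in $\pi_\fd(\xi)$ gives $\pi_\fd(\xi')$. Setting $x_1=\dots=x_{m-1}=0$ gives the function $(\xi'',x_m)$, with $\xi''$ evaluated in $\fd$. By induction and Lemma \ref{LemModels}, an element killed by all the $\pi_\fd$ therefore lies in $K$.

The operator $\ad z^{(m)}$ commutes with $U$. By (\ref{Dots}) it agrees with $-\ad z^{(j)}$ on $a_j$ and $b_j$. So it preserves the $U$-module generated by the $a_j$ and $b_j$. The subring generated by this module is thus stable under all the generators of $\q_m^D$, and hence equals $K$.

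\medskip\noindent\textbf{Step 2: The linear term in $x_m$.}
If $\xi$ lies in the kernel of $\q_m^D\to\q_{m-1}^D$, then $\pi_\fd(\xi)$ vanishes at $x_m=0$. Define $\lambda(\xi)\in\E$ by
\[
\pi_\fd(\xi)=\big(\lambda(\xi),x_m\big)+O(x_m^2).
\]
The formula for the Poisson bracket shows that $\lambda$ is a homomorphism of Lie rings and of $U$-modules. We have
\[
\lambda(a_j)=x_j^+,\qquad\lambda(b_j)=x_j^-,\qquad\lambda(z^{(m)})=z .
\]
By Step 1 and the end of Subsection \ref{SubSplit}, $\lambda$ restricts to a graded homomorphism $K\to\F$. It suffices to show that this restriction is injective.

\medskip\noindent\textbf{Step 3: The map $K^{\ab}\to\F^{\ab}$ is injective.}
Here $K^{\ab}=K/[K,K]$, and $\F^{\ab}=W^+\oplus X$ by Lemma \ref{LemSplit}(3). Relation (\ref{CYB}) for the triples $(i,j,m)$, $(m,i,j)$ and $(i,m,j)$ gives, in $K^{\ab}$,
\begin{equation}
r_{ij}\cdot(a_i+a_j)=0,\qquad r_{ij}\cdot(b_i+b_j)=0,\qquad r_{ij}\cdot(b_j-a_i)=0. \label{AbRels}
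\end{equation}
Together with (\ref{CC}), these imply $r_{ij}\cdot t_k=0$ in $K^{\ab}$ for all $i,j,k<m$. We also have $z^{(i)}\cdot t_j=0$ for $i\neq j$, $i<m$, and $z^{(j)}\cdot t_j=-z^{(m)}\cdot t_j$. Since $z^{(m)}$ commutes with $U$, the submodule $U\cdot t_j$ of $K^{\ab}$ is spanned by the elements
\[
t_{\omega,j}=\ad z_1^{(m)}\cdots\ad z_k^{(m)}(t_j),
\]
where $\omega=z_1\cdots z_k$ runs over the words in $D$. Note that $\lambda(t_{\omega,j})$ is the basis element $\omega x_j$ of $X$.

Every element of $K^{\ab}$ can therefore be written as
\[
\nu=\sum_j u_j\cdot a_j+\sum_{\omega,j}c_{\omega,j}\,t_{\omega,j}\qquad(u_j\in U,\ c_{\omega,j}\in\Z).
\]
Put $v=\sum_ju_j\cdot x_j\in\F$. The image of $\nu$ in $\F^{\ab}$ is the class of $v^++\sum c_{\omega,j}\,\omega x_j$. Suppose that this class is zero. Since $v^+\in\F^+=\Lie(W^+)$, it follows that all the $c_{\omega,j}$ vanish and that
\begin{equation}
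v^+\in[\F^+,\F^+]. \label{Comm}
\end{equation}

Add a new dot $d$, put $D'=D\sqcup\{d\}$, and consider
\[
\tilde\nu=\sum_ju_j\cdot d^{(j)}\in\q_{m-1}^{D'} .
\]
Let $\fd$ be any $D'$-marked Manin triple. It is also $D$-marked, so $v$ defines a polynomial map $\fd^{m-1}\to\fd$. We have
\[
\pi_\fd(\tilde\nu)=\sum_ju_j\cdot(d,x_j)=(d,v)=(d,v^+),
\]
because $d\in\fd^-$ and $\fd^-$ is isotropic. For $g,g'\in\fd^+$ we have $(d,[g,g'])=([d,g],g')=0$, because $d$ normalizes $\fd^+$. So (\ref{Comm}) gives $\pi_\fd(\tilde\nu)=0$. By the induction hypothesis, applied to $D'$, we conclude that $\tilde\nu=0$.

Finally, there is a homomorphism
\[
\q_{m-1}^{D'}\longrightarrow K^{\ab}\rtimes\q_{m-1}^D
\]
which sends $d^{(j)}$ to $a_j$ and fixes the other generators. Indeed, the relations (\ref{Dots}) involving $d$ become
\[
[a_i,a_j]=0,\quad z^{(i)}\cdot a_j=0,\quad r_{ij}\cdot a_k=0,\quad r_{ij}\cdot(a_i+a_j)=0,
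\]
with distinct indices. All of these hold in $K^{\ab}$, by (\ref{Dots}), (\ref{CC}) and (\ref{AbRels}). The homomorphism sends $\tilde\nu$ to $\nu$. Hence $\nu=0$.

\medskip\noindent\textbf{Step 4: Conclusion.}
By Step 3, $K^{\ab}$ is torsion-free. It is finitely generated in each degree, so it has a homogeneous $\Z$-basis. Choose homogeneous lifts of this basis to $K$. They generate $K$, since $K$ is positively graded.

Their images in $\F$ are linearly independent over $\Q$ modulo $[\F,\F]$. As $\F$ is a free graded Lie algebra, these images are part of a free generating set. So the free Lie ring on the lifts maps onto $K$, and its composite map to $\F$ is injective. Hence $\lambda$ is injective on $K$. \qed

\section{The Faithful Integral Expansion of $\PV$}
\label{SecMain}

\subsection{Overview}

We can now state and prove the main theorem.

\begin{theorem}
\label{ThmMain}
For every $n\geq2$:
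\begin{enumerate}
\item[(a)] The map $\mu:\pv\to\gr\Z\PV$ is an isomorphism, and each $I^k/I^{k+1}$ is free abelian.
\item[(b)] $\bigcap_kI^k=0$, and $\PV$ is residually torsion-free nilpotent.
\item[(c)] An element $a\in\Z\PV$ lies in $I^k$ if and only if $\rho_\fd(a)\equiv0\pmod{\hbar^k}$ for every Manin triple $\fd$.
\end{enumerate}
\end{theorem}

By (b) and (c), the maps $\rho_\fd$ are jointly injective on $\Z\PV$. The theorem and its proof also have the following consequences.

\begin{corollary}
\label{CorUFTI}
$\PV$ has an integral universal finite type invariant, and every such invariant is injective on $\Z\PV$.
\end{corollary}

\begin{corollary}
\label{CorLCS}
Let $\gamma_k$ be the lower central series of $\PV$. Then $\bigoplus_k\gamma_k/\gamma_{k+1}\cong\qtr$ as Lie rings, each $\gamma_k/\gamma_{k+1}$ is free abelian, and $\gamma_k=\PV\cap(1+I^k)$.
\end{corollary}

\begin{corollary}
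\label{CorGroup}
$\PV$ is bi-orderable, and is residually a finite $p$-group for every prime $p$. The virtual braid group $\vB$ is residually finite.
\end{corollary}

\begin{corollary}
\label{CorFlat}
Parts (a) and (b) of Theorem \ref{ThmMain} also hold for $\PF$ and the enveloping ring of its Lie ring.
\end{corollary}

Section 5 of the corrected version of \cite{BEER} defines a graded map $\zeta_n$ from $\Q\otimes\qtr$ to Enriquez's algebra $U_n^{\mathrm{univ}}$, and asks whether it is injective. We need only its defining property: for each solution $r\in A\otimes A$ of the classical Yang-Baxter equation, the induced map $\Q\otimes\qtr\to A^{\otimes n}$ factors through $\zeta_n$.

\begin{corollary}
\label{CorZeta}
The map $\zeta_n$ is injective for every $n$.
\end{corollary}

It remains to pass from Poisson brackets to the maps $\phi_\fd$, and from these to the group.

\subsection{From Poisson Brackets to Enveloping Algebras}

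\begin{proposition}
\label{PropEnv}
The abelian groups $\qtr$ and $\pv$ are free, and $\qtr$ embeds in $\pv$. Every nonzero homogeneous element of $\Q\otimes\pv$ has nonzero image under some $\phi_\fd$.
\end{proposition}

\begin{proof}
By Theorem \ref{ThmPoisson}, $\qtr$ is torsion-free. It is finitely generated in each degree, hence free. The Poincar\'e-Birkhoff-Witt theorem then gives the rest of the first sentence.

Put $A=\Q\otimes\pv$, with the coproduct for which the $r_{ij}$ are primitive. Suppose that $0\neq\alpha\in A_k$ is killed by every $\phi_\fd$, with $k$ minimal. Clearly $k\geq1$. Take Manin triples $\fd_1,\fd_2$ with $r$-matrices $r_1,r_2$, and take $c\in\Q^\times$. Their direct sum, with the form on $\fd_1$ divided by $c$, has $r$-matrix $cr_1+r_2$. Hence
\[
\sum_{p=0}^kc^p\,(\phi_{\fd_1}\otimes\phi_{\fd_2})\big(\Delta_{p,k-p}\,\alpha\big)=0,
\]
where $\Delta_{p,k-p}\,\alpha$ is the component of $\Delta\alpha$ in $A_p\otimes A_{k-p}$. Since $c$ is arbitrary, each term vanishes.

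By minimality of $k$, the linear forms which factor through some $\phi_\fd$ span $A_p^*$ for every $p<k$. So $\Delta_{p,k-p}\,\alpha=0$ for $0<p<k$. Thus $\alpha$ is primitive, and therefore lies in $\Q\otimes\qtr$.

In the Poincar\'e-Birkhoff-Witt filtration of $U(\fd)^{\otimes n}$, each $\phi_\fd(r_{ij})$ has degree at most 2. So the image of the Lie element $\alpha$ has degree at most $k+1$, and its symbol in that degree is $\pi_\fd(\alpha)$. By Theorem \ref{ThmPoisson} this symbol is nonzero for some $\fd$, which is a contradiction.
\end{proof}

\subsection{Proofs of the Theorem and its Corollaries}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Part (b) follows from Theorem \ref{ThmHopf} and Lemma \ref{LemUnip}.

Let $\alpha\in\pv$ be homogeneous with $\mu(\alpha)=0$. Taking $a=0$ in (\ref{Leading}) gives $\phi_\fd(\alpha)=0$ for all $\fd$. So $\alpha=0$ by Proposition \ref{PropEnv}. Hence $\mu$ is an isomorphism, and the same proposition gives freeness. This proves (a).

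One direction of (c) was noted in Subsection \ref{SubManin}. For the other, suppose that $a\in I^l\setminus I^{l+1}$ with $l<k$. Its class is $\mu(\alpha)$ for a nonzero $\alpha$ of degree $l$. By Proposition \ref{PropEnv} and (\ref{Leading}), the coefficient of $\hbar^l$ in some $\rho_\fd(a)$ is nonzero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorUFTI}]
Choose a homogeneous $\Z$-basis $\{\beta\}$ of $\pv$. For each $\beta$ of degree $k$, choose $\tilde\beta\in I^k$ with class $\mu(\beta)$. By (a), every $a\in\Z\PV$ has a unique $I$-adic expansion $\sum c_\beta\tilde\beta$ with $c_\beta\in\Z$. Put $Z(a)=\sum c_\beta\beta$. This is an integral universal finite type invariant.

If $a\neq0$, then by (b) we have $a\in I^k\setminus I^{k+1}$ for some $k$. For any universal finite type invariant, the degree $k$ term of its value on $a$ is the preimage under $\mu$ of the class of $a$, which is nonzero.
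\end{proof}

\begin{proof}[Proof of Corollary \ref{CorLCS}]
Reducing (\ref{QYB}) and (\ref{QC}) modulo $\gamma_3$ gives a surjection $\qtr\to\bigoplus_k\gamma_k/\gamma_{k+1}$. Compose it with the map to $\gr\Z\PV$ induced by $g\mapsto g-1$. The composite is the restriction of $\mu$ to $\qtr$, which is injective. So the surjection is an isomorphism, and each map $\gamma_k/\gamma_{k+1}\to I^k/I^{k+1}$ is injective. The last claim follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorGroup}]
Residually torsion-free nilpotent groups are bi-orderable. Finitely generated torsion-free nilpotent groups are residually finite $p$-groups for every $p$ \cite{Gru}. Finally, $\PV$ has finite index in $\vB$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorFlat}]
As observed in \cite{BEER}, the quotient map $\PV\to\PF$ has a section, given by $R_{ij}\mapsto R_{ij}$ for $i<j$. The same formula gives a section for the enveloping rings, and these sections are compatible with $\mu$. Statements (a) and (b) pass to retracts.
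\end{proof}

\begin{proof}[Proof of Corollary \ref{CorZeta}]
The kernel of $\zeta_n$ is graded and is killed by every $\phi_\fd$. It is zero by Proposition \ref{PropEnv}.
\end{proof}

\section{Final Remarks}
\label{SecFinal}

\subsection{Stronger Properties of $\PV$}

For $n\geq4$ the group $\PV$ is not 1-formal \cite{BEER,SW2}. So the invariant of Corollary \ref{CorUFTI} cannot be chosen to be a Hopf algebra expansion, even over $\Q$. The maps $\rho_\fd$ are multiplicative and, by Theorem \ref{ThmMain}(c), still detect the whole filtration, but they take values in other algebras.

Our representations are faithful only as a family, and we do not know whether $\vB$ is linear. Also, the proof of Theorem \ref{ThmPoisson} shows that the kernel of $\qtr\to\mathfrak{qtr}_{n-1}$ is a free Lie ring. We have neither used nor proved the corresponding statement for the groups, whose status is discussed in \cite{SW1}.

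\subsection{Other Groups}

It is natural to ask whether parts (a) and (b) of Theorem \ref{ThmMain} have analogues for the pure virtual Artin groups \cite{BPT} of other finite Coxeter types. Both of our arguments depend on having strands, and they do not settle this question.

\end{document}
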